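\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem*{teono}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Car}{\mathsf C^{-1}}
\newcommand{\bM}{\mathbf M}
\newcommand{\HH}{\mathbb H}
\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}

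\begin{document}

\title[Modularity of Fontaine--Laffaille modules]{Modularity of Fontaine--Laffaille modules of arbitrary Hodge type over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a curve of genus $g$ over a finite field of characteristic $p$, with a reduced divisor $D$ of degree $n$. We prove an analogue of Serre's modularity conjecture for $\GL(r)$ over the function field of $X$, with coefficients of the same characteristic $p$, when $p$ is large in terms of $g$, $n$ and $r$. First, we bound the height of a complete family of logarithmic connections by that of an associated family of Higgs bundles. Second, we deduce that stable Fontaine--Laffaille modules modulo $p$ do not move in families. Third, we show that each of them is the reduction of the $F$-crystal of a cuspidal automorphic representation unramified outside $D$. No regularity or ordinarity is assumed.
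\end{abstract}

\maketitle

\section{Introduction}

Serre's conjecture asserts that odd irreducible two-dimensional Galois representations of $\mb Q$ modulo $p$ come from modular forms. Its proof by Khare and Wintenberger \cite{KW} rests on lifting them to characteristic zero without adding ramification. Over a function field of characteristic $p$, and for coefficients of odd characteristic $\ell\neq p$, the corresponding lifts exist in any rank by the work of de Jong \cite{dJ} and Gaitsgory \cite{Gai}. They are automorphic by Lafforgue \cite{Laf}.

Much less is known when the coefficients also have characteristic $p$. Nicole and Rosso \cite{NR} give this as a motivation for their families of Drinfeld modular forms. Following Goss \cite{Goss}, they ask which representations with values in characteristic $p$ are modular, and with what ramification. The representations attached to Drinfeld eigenforms by B\"ockle \cite{Boc} are only characters.

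The aim of this article is to prove a non-abelian modularity theorem in this setting. The residual objects are Fontaine--Laffaille modules modulo $p$. Those with trivial Hodge filtration are the unramified Galois representations over finite fields of characteristic $p$. Those of rank two with weights $0,1$ and a logarithmic pole at $\infty$ lead to Drinfeld modular forms. We treat all Hodge types at once, including those with repeated weights.

Let $X$ be a smooth projective curve of genus $g$ with field of constants $\mb F_q$, and $D$ a reduced divisor of degree $n\ge0$. Fix a lift of $(X,D)$ to $\mb Z_p$ and a sufficiently large finite field $k$ of characteristic $p$. A \emph{Fontaine--Laffaille module} over $k$, in the sense of Faltings \cite{Fal89}, is a vector bundle $\overline M$ on $X\otimes_{\mb F_p}k$ with a logarithmic connection, a Griffiths transversal filtration, and an isomorphism
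\[
\Phi:\Car(\gr\overline M)\xrightarrow{\ \sim\ }\overline M ,
\]
where $\Car$ is the inverse Cartier transform. We call it \emph{stable} if the Higgs bundle $\gr \overline M$ is stable; this condition plays the role of absolute irreducibility. A \emph{lift} is a logarithmic $F$-crystal, with coefficients in a possibly ramified extension of $W=W(k)$, which gives back $\overline M$ with its filtration and divided Frobenius (Definition \ref{dfn:lift}).

\begin{teono}[Thm.\ \ref{thm:main}]
There is a constant $p_0=p_0(g,n,r)$ with the following property. Let $p>p_0$ and let $\overline M$ be a stable Fontaine--Laffaille module of rank $r$ on $(X,D)$. Then:
\begin{itemize}
\item $\overline M$ is modular: it has a lift whose $F$-isocrystal corresponds to a cuspidal automorphic representation of $\GL(r)$ unramified outside $D$;
\item its lifts with fixed determinant are parametrized by a reduced complete intersection $R$, finite and flat over $W$, and they give exactly $\dim_kR/pR$ cuspidal representations.
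\end{itemize}
\end{teono}

The constant depends neither on $q$ and $k$ nor on the Hodge numbers. Two special cases are a modularity theorem of level one for unramified Galois representations modulo $p$ (Cor.\ \ref{cor:galois}) and a construction of Drinfeld eigenforms of weight two (Cor.\ \ref{cor:drinfeld}).

The closest earlier results are in rank two. Mochizuki \cite{Moc} lifts nilpotent indigenous bundles under an ordinarity hypothesis, which makes the lifting problem \'etale; see also \cite{LSYZ}. Yang and Zuo \cite{YZ} relate periodic Higgs bundles on the line with four marked points to abelian varieties of $\GL_2$-type, by means of the Langlands correspondence, and ask what happens for more points. Periodic Higgs bundles are the graded objects of Fontaine--Laffaille modules \cite{LSZ19}.

The last step of our proof is the one used in \cite{dJ,KW}: a ring presented with as many relations as generators, and finite modulo $p$, is flat. To obtain such a presentation we do not lift the Hodge filtration. We deform $\overline M$ as a gauge in the sense of Fontaine and Jannsen \cite{FJ}, and regard $F$-crystals as fixed points of Frobenius, as Deligne does in \cite{Del}. Automorphy of the lifts is then Abe's theorem \cite{Abe}. The difficulty is finiteness modulo $p$, which we deduce from a geometric inequality. For a family $\mc E$ of bundles of degree zero on a curve, parametrized by a projective curve, put $h(\mc E)=-\ch_2(\mc E)$.

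\begin{teono}[Thm.\ \ref{thm:height}]
There is a constant $c=c(g,n,r)$ such that the following holds in characteristic $p>c$. Let $\mc M$ and $\mc N$ be complete one-parameter families of semistable logarithmic connections and of semistable Higgs bundles. Suppose that their generic members are filtered, with the same stable graded Higgs bundle, and that the connection has split residues. Then $h(\mc M)\le c\,h(\mc N)$.
\end{teono}

The inverse Cartier transform multiplies heights by $p$. For $p>c$, a family which it preserves therefore has height zero and is constant. The inequality is proved by passing to characteristic zero, where we show that a connection with a given stable graded Higgs bundle cannot degenerate to one with a different graded bundle.

Several questions are left open:
\begin{itemize}
\item \emph{The size of $p_0$.} Our proof gives no explicit value. Some restriction on $p$ is needed for rigidity: Laszlo \cite{Las} found a non-constant family of Frobenius-periodic bundles for $p=g=r=2$.
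\item \emph{Wild level.} Can the ring $R$ be spread over the non-noetherian Iwasawa algebra of \cite{NR}? This should give access to Drinfeld modular forms of all weights.
\item \emph{Other groups.} Does the height inequality hold for principal bundles under any reductive group?
\end{itemize}

\section{Fontaine--Laffaille modules and their lifts}

We assume $p>\max(r,2)$, and that $k$ contains $\mb F_q$ and the residue fields of $D$. Let $(\mc X,\mc D)$ be the fixed lift of $(X,D)$. For a $W$-algebra $\Lambda$ we put $\mc X_\Lambda=\mc X\otimes_{\mb Z_p}\Lambda$, written $X_\Lambda$ if $p=0$ in $\Lambda$. When $\Lambda$ is complete local we work on the formal completion; by Grothendieck's existence theorem this makes no difference for global objects. The scheme $X_k$ is a disjoint union of $[\mb F_q:\mb F_p]$ curves. They are permuted cyclically by $F=\mathrm{Frob}_X\times\mathrm{id}$, which is finite and flat of degree $p$.

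On any pointed curve, $\Omega$ is the sheaf of differentials with logarithmic poles along $D$. Connections and Higgs fields take values in $\Omega$. Stability and semistability are geometric, are tested on invariant subsheaves, and are required on every connected component. A stable object has only scalar endomorphisms.

\subsection{Reminders on the inverse Cartier transform}

Locally on the $p$-adic completion of $\mc X$, choose an \'etale coordinate $w$ such that $dw/w$ generates $\Omega$, and put $\partial=w\,d/dw$. A \emph{Frobenius lift} $\varphi$ is a local lift of $\mathrm{Frob}_X$ with $\varphi^*\mc D=p\mc D$, extended linearly to the coefficients. Two lifts satisfy $\varphi'(w)=\varphi(w)\exp(p\eta)$ for a function $\eta$.

Let $T$ be a $k$-scheme and $(N,\theta)$ a relative Higgs bundle on $X_T$ with $\theta^r=0$. The connection $\Car(N)$ is locally $F^*N$ with $\nabla=\nabla^{\rm can}+\frac{d\varphi}{p}(F^*\theta)$. The pieces for two lifts are glued by $\exp(\eta F^*\theta_\partial)$; see \cite{OV,LSZ15,LSYZ}.

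\begin{lem}\label{lem:cartier}
\begin{enumerate}
\item The residue of $\Car(N)$ at $x$ is conjugate to that of $\theta$ at $F(x)$.
\item If $T$ is noetherian, $\Car(N)$ and $F^*N$ have the same class in the Grothendieck group of coherent sheaves.
\item Over a field, if $N$ is semistable (resp.\ stable) of degree zero, so is $\Car(N)$.
\end{enumerate}
\end{lem}

\begin{proof}
The map $d\varphi/p$ sends $dw/w$ to $dw/w$ plus a regular form, which gives (1). The gluing maps act trivially on the graded pieces of the filtration by the $F^*\ker\theta^j$, which gives (2).

For (3), work at a generic point with $\varphi(w)=w^p$. The $p$-curvature is $\nabla_\partial^p-\nabla_\partial=-F^*\theta_\partial$. A horizontal subspace is thus invariant under $F^*\theta$, hence under $\nabla^{\rm can}$, and comes by Cartier descent from a $\theta$-invariant subspace. So the horizontal subbundles are the $\Car(N')$ for $N'$ a Higgs subbundle, and degrees are multiplied by $p$.
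\end{proof}

\begin{dfn}
A \emph{filtered connection} is a bundle with connection $(M,\nabla)$ together with a decreasing filtration by subbundles such that $\nabla\Fil^i\subset\Fil^{i-1}\otimes\Omega$. A \emph{filtered Higgs bundle} is a Higgs bundle $(N,\theta)$ with an increasing filtration by subbundles such that $\theta\,\Fil_i\subset\Fil_{i-1}\otimes\Omega$. In both cases the graded object is a Higgs bundle $(\bigoplus H^i,\theta)$ with $\theta$ of degree $-1$.

We say that $M$ has \emph{split residues} if, at each point $x$ of $D$, some splitting $M_x\cong\gr M_x$ of the filtration carries $\Res\nabla$ to $\Res\theta$.
\end{dfn}

\begin{lem}\label{lem:split}
A Fontaine--Laffaille module has split residues.
\end{lem}

\begin{proof}
Let $\nu_x$ be the residue at $x\in D(k)$. By Lemma \ref{lem:cartier}(1),
\[
\rk\nu_x^j=\rk(\gr\nu_{F(x)})^j\le\rk\nu_{F(x)}^j .
\]
Going around the orbit of $x$ gives equality. Hence every power of $\nu=\nu_x$ is strict: $\nu^j(\Fil^i)=\Fil^{i-j}\cap\operatorname{im}\nu^j$. Take a homogeneous Jordan basis for $\gr\nu$, and let $v$, of degree $i$, generate a chain of length $j$. A lift $\tilde v\in\Fil^i$ has $\nu^j\tilde v\in\nu^j(\Fil^{i+1})$, so it can be corrected to satisfy $\nu^j\tilde v=0$. These lifts and their images under the powers of $\nu$ define the splitting.
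\end{proof}

In a stable graded Higgs bundle the degrees which occur are consecutive, since otherwise the bundle would decompose. Shifting on each component, we always take them in $[0,r-1]$.

\subsection{Gauges modulo $p$}

What follows is an explicit version, with coefficients and logarithmic poles, of the gauges of \cite{FJ}; compare \cite{Bha,Dri,Shen}. Fix weights $a_1,\dots,a_r\in[0,r-1]$ on each component of $X_k$. For each $x\in D(k)$ fix a nilpotent matrix $J_x$ which is in Jordan form up to the order of the basis and lowers weights by one. Let
\[
\mc B=\mc O_{\mc X_\Lambda}[t,u]/(tu-p),\qquad \deg t=-1,\quad \deg u=1 .
\]

\begin{dfn}
A \emph{pre-gauge} over $\Lambda$ is a graded $\mc B$-module $\bM$, locally free on generators $e_j$ of degrees $a_j$, with a $\Lambda[t,u]$-linear map $\nabla:\bM\to\bM\otimes\Omega$ of degree $-1$, such that
\begin{itemize}
\item $\nabla(fm)=f\nabla m+t\,m\otimes df$ for every function $f$;
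\item the fibre at the section of $\mc D$ lifting $x$ has a basis of degrees $a_j$ in which $\Res\nabla=J_x$.
\end{itemize}
We put $M=\bM/(t-1)$ and $N=\bM/(u-1)$.
\end{dfn}

Suppose that $\Lambda$ is a $k$-algebra. Then $M$ is a filtered connection with split residues, where $\Fil^i$ is spanned by the $e_j$ with $a_j\geq i$. Likewise $N$ is a filtered Higgs bundle, where $\Fil_i$ is spanned by the $e_j$ with $a_j\le i$. Both have graded object $H=\bM/(t,u)$.

\begin{dfn}
A \emph{gauge} over a $k$-algebra is a pre-gauge with a horizontal isomorphism $\Phi:\Car(N)\cong M$. Over a field, it is \emph{stable} if $H$ is stable.
\end{dfn}

A stable Fontaine--Laffaille module defines a stable gauge with $N=H$. Indeed, extend its Rees module $\bigoplus \Fil^it^{-i}$ from $\mc O[t]$ to $\mc O[t,u]/(tu)$ and use Lemma \ref{lem:split}. We shall prove the main theorem for all stable gauges.

For a gauge over a field, the degree on one component is $p$ times the degree on the next, so all degrees vanish. If $H$ is stable then so are $M$ and $N$, as one sees by taking the graded object of an invariant subsheaf.

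Let $\overline\bM$ be a gauge over $k$. The isomorphism $F^*\det\overline M\cong\det\overline M$ defines a character $\pi_1(X)\to k^\times$ \cite[4.1.1]{Katz}. We denote by $\delta$ the unit-root $F$-crystal of its Teichm\"uller lift.

\subsection{Gauges in characteristic zero}

Let $\Lambda$ be a complete noetherian local $W$-algebra with finite residue field and no $p$-torsion, and let $\bM$ be a pre-gauge over $\Lambda$. We identify $N$ with the lattice in $M[1/p]$ spanned by the $p^{-a_j}e_j$. The operator induced on $N$ is then $p\nabla$. The pair $(M,N)$ determines $\bM$, whose part of degree $i$ is $M\cap p^iN$. The next lemma uses the gluing argument of \cite{Fal89}.

\begin{lem}\label{lem:frob}
The local bundles $\varphi^*N$ glue to a bundle with connection $\varphi^*(\bM)$. Its reduction modulo $p$ is $\Car(N/p)$, and its residue at $x$ is conjugate to $J_{F(x)}$. Its formation commutes with base change between such rings $\Lambda$.
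\end{lem}

\begin{proof}
Since $\varphi^*\Omega\subset p\Omega$ and $p\nabla$ preserves $N$, the connection of $\varphi^*M[1/p]$ preserves $\varphi^*N$. Its residue is the pullback of that of $p\nabla$ on $N$. The connections $\varphi^*M$ for different lifts are glued by the Taylor isomorphisms
\[
\varphi'^*m\longmapsto\sum_{j\ge0}\frac{\eta^j}{j!}\,\varphi^*\big((p\nabla_\partial)^jm\big).
\]
From $p^{r-1}N\subset M\subset N$ we get $(p\nabla_\partial)^jN\subset p^{j-r+1}N$. For $j\ge p$ we have $j-v_p(j!)\ge p-1\ge r$, and this quantity tends to infinity. The series therefore preserves the lattices, and its terms with $j\ge p$ vanish on them modulo $p$. What remains is the exponential which defines $\Car$.
\end{proof}

\begin{dfn}\label{dfn:lift}
A \emph{gauge} over $\Lambda$ is a pre-gauge with a horizontal isomorphism $\Phi:\varphi^*(\bM)\cong M$. A \emph{lift} of $\overline\bM$ is a gauge over the ring of integers $O$ of a finite extension of $W[1/p]$, with determinant $\delta$, whose reduction modulo the maximal ideal is $\overline\bM$.
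\end{dfn}

Here $\det N$ is identified with $\det M$ by the evident power of $p$. In particular a lift is a logarithmic $F$-crystal $(M,\nabla,\Phi|_{\varphi^*M})$ with constant Hodge numbers.

Put $U=X\setminus D$. We use two known theorems.
\begin{itemize}
\item[(K)] Restriction to $U$ is an equivalence between convergent log-isocrystals on $(X,D)$ with nilpotent residues and overconvergent isocrystals with unipotent monodromy along $D$ \cite[Thm.\ 6.4.5]{Ked07}.
\item[(A)] Irreducible overconvergent $F$-isocrystals of rank $r$ on $U$, with coefficients in $\overline{\mb Q}_p$ and determinant of finite order, correspond bijectively to cuspidal representations of $\GL(r)$ unramified on $U$ with central character of finite order. The correspondence preserves local $L$-factors of pairs at all places \cite[Thm.\ 4.2.2]{Abe}.
\end{itemize}

\begin{prop}\label{prop:abe}
Let $\bM$ be a lift of a stable gauge. There is a cuspidal automorphic representation $\pi(\bM)$ of $\GL(r)$, unramified outside $D$, which has the same local $L$-factors as the $F$-isocrystal $M[1/p]$.
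\end{prop}

\begin{proof}
The connection $M[1/p]$ has a Frobenius structure, so it is convergent, and its residues are nilpotent. By (K), a proper non-zero subobject of its restriction to $U$ extends to a subconnection with nilpotent residues, which has degree zero. Intersecting with $M$ and reducing gives a proper horizontal subsheaf of $\overline M$ of degree $\geq0$. This contradicts stability. The same argument applies after enlarging $O$. Finally, the determinant has finite order after a constant twist, so (A) applies.
\end{proof}

\section{Connections with a given graded Higgs bundle}

In this section $K_0$ is an algebraically closed field of characteristic zero. We fix a smooth connected projective pointed curve $(C,D)$ over $K_0$, and a stable graded Higgs bundle $H$ of degree zero on it. An \emph{$H$-connection} over a $K_0$-algebra $B$ is a filtered connection on $C_B$ with an isomorphism $\gr M\cong H_B$. We first construct functions which separate $H$-connections. We then show that these functions have no pole wherever the connection has an integral model, even if the model is not assumed to respect the filtration.

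\subsection{Coordinates}

Let $\End^jH$ be the sheaf of endomorphisms of degree $j$, and put
\[
Y_j=\HH^1\big(C,\ \End^jH\xrightarrow{[\theta,\cdot]}\End^{j-1}H\otimes\Omega\big),\qquad j\ge1 .
\]
The group $\HH^0$ of this complex vanishes, by stability. Fix an affine cover $(C_a)$ of $C$. Two $H$-connections $M,M'$ over $B$ are \emph{congruent to order $j$} if there are filtered isomorphisms $f_a:M\to M'$ over the $C_a$, inducing the identity on $H$, such that
\[
f_a-f_b\in\Fil^j,\qquad \nabla'f_a-f_a\nabla\in\Fil^{j-1}\otimes\Omega .
\]
This always holds for $j=1$, and for $j>r$ it means that $M\cong M'$. The leading terms of the two expressions form a cocycle. Its class $y_j(M,M')\in Y_j\otimes B$ vanishes exactly when the $f_a$ can be corrected to a congruence of order $j+1$.

\begin{lem}\label{lem:coord}
The class $y_j(M,M')$ does not depend on the $f_a$. In particular it commutes with base change.
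\end{lem}

\begin{proof}
Two choices differ by local automorphisms $g_a\in1+\Fil^1$ with $g_a-g_b\in\Fil^j$ and $[\nabla,g_a]\in\Fil^{j-1}\otimes\Omega$. If $g_a\in 1+\Fil^l$ with $l<j$, the leading terms glue to an endomorphism of $H_B$ of degree $l$ commuting with $\theta$, which must vanish. Hence $g_a\in1+\Fil^j$, and the cocycle changes by a coboundary.
\end{proof}

\subsection{Degenerations}

The following lemma says that $H$-connections with split residues form a closed subset of the moduli space of connections. Closedness of such subsets is a question of Simpson \cite{Sim10}, studied in rank two by Dimakis and Schulz \cite{DS}. Our proof is a local form of the fact, used by Faltings \cite{Fal93}, that a relative connection induces a connection on the determinant of cohomology.

\begin{lem}\label{lem:closed}
Let $T$ be a smooth connected projective curve over $K_0$ with function field $K$, and let $O$ be its local ring at a closed point $t_0$, with uniformizer $z$. Let $M$ be an $H$-connection over $K$ with split residues. Let $\mc M\subset M$ be a vector bundle on $C_O$ with generic fibre $M$ which is preserved by $\nabla$. Then, for the induced filtration, $\gr\mc M=z^mH_O$ for some integer $m$.
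\end{lem}

\begin{proof}
For a coherent sheaf $\mc G$ on $C_O$ killed by a power of $z$, viewed on the surface $C\times T$, we have $\ch_2(\mc G)=\sum_j\deg(z^j\mc G/z^{j+1}\mc G)$. For two coherent models $\mc A,\mc A'$ of a bundle on $C_K$ put
\[
[\mc A:\mc A']=\ch_2(\mc A/\mc A'')-\ch_2(\mc A'/\mc A''),
\]
where $\mc A''$ is any common submodel. This index is additive with respect to filtrations. The main point is to prove
\begin{equation}\label{eq:index}
[H_O:\gr\mc M]=0 .
\end{equation}

\emph{Step 1: trivializations.} Choose the cover so that each point of $D$ lies in only one $C_a$. Over each $C_a$ choose a splitting $M\cong H_K$ which carries $\Res\nabla$ to $\Res\theta$ at the points of $D$. The transition maps are $1+\xi_{ab}+(\text{terms of degree}\ge2)$, where $\xi_{ab}$ is a cocycle of degree one. For $x\in D$ choose a full flag in $H_x$, defined over $K_0$ and spanned by homogeneous vectors, for which $\Res\theta$ is strictly triangular. It gives a flag in $M_x$ with the same property for $\Res\nabla$.

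\emph{Step 2: a residue formula.} Let $\mc E$ be any vector bundle on $C\times T$ with generic fibre $M$. The flags extend along $D\times T$. Let $\mc P\subset\End\mc E$ be the subsheaf preserving them, and $\mc P'\subset\End\mc E\otimes\Omega$ the subsheaf with strictly triangular residues. The trace pairs $\mc P'$ and $\mc P$ into the sheaf $\Omega^1_C$ of regular differentials.

The Atiyah class of $\mc E$ has a component along $C$ and a component along $T$. Up to a universal sign, $\ch_2(\mc E)\in H^2(C\times T,\Omega^2_{C\times T})=K_0$ is the trace of their cup product. The second component is represented by $\Delta_a-\Delta_b\in\mc P\otimes\Omega_T^1$, for local connections $\Delta_a$ along $T$ which preserve the flags. We may therefore replace the first component by its image in $H^1(\mc P')$.

Now $\nabla$ has poles along finitely many fibres of $C\times T\to T$. If the $\nabla_a$ are local regular connections on $\mc E$ along $C$, the image in $H^1(\mc P')$ is, up to sign, the boundary of the polar parts of $\nabla-\nabla_a$ along these fibres. Consequently
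\begin{equation}\label{eq:residue}
\ch_2(\mc E)=\pm\sum_{t\in T}\Res_t\Big[\tr\big((\nabla-\nabla_a)(\Delta_a-\Delta_b)\big)\Big],
\end{equation}
where the bracket is a class in $H^1(C,\Omega_C^1)\otimes(\Omega^1_K/\Omega^1_{T,t})=\Omega^1_K/\Omega^1_{T,t}$. The term at $t$ depends only on $\mc E$ over $\mc O_{T,t}$. For the model $\mc M$ the term at $t_0$ is zero, because $\nabla$ has no pole there.

\emph{Step 3: a second model.} For every large integer $s$, the lattices $\bigoplus_iz^{-si}H^i_O$ on the $C_a$ glue to a model $\mc M_s$ of $M$. To compute its term at $t_0$, let $\Delta_a$ be $d_T+si\,dz/z$ on $H^i$, and let $\nabla_a$ be a graded connection on $H|_{C_a}$ defined over $K_0$. Then $\nabla-\nabla_a$ is $\theta$ plus terms of degree $\ge0$, and $\Delta_a-\Delta_b$ is $\pm(d_T+s\,dz/z)\xi_{ab}$ plus terms of degree $\geq 2$.

Let $f\in H^1(C,\Omega^1_C)\otimes K=K$ be the class of $\tr(\theta\xi_{ab})$. Since $\theta$ is constant along $T$, the bracket in \eqref{eq:residue} is $\pm(df+sf\,dz/z)$. Its residue is $\pm sf_0$, where $f_0$ is the constant term of the Laurent expansion of $f$. Extending $\mc M$ and $\mc M_s$ in the same way away from $t_0$, we find $[\mc M_s:\mc M]=\pm sf_0$, with a sign independent of $s$. On the other hand,
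\[
[\mc M_s:\mc M]=[\gr\mc M_s:\gr\mc M]=s\sum_ii\deg H^i+[H_O:\gr\mc M].
\]
The two expressions agree for all large $s$, and $K_0$ has characteristic zero. This proves \eqref{eq:index}.

\emph{Step 4: stability.} Since $\deg H=0$, we may multiply $\mc M$ by a power of $z$ and assume $\gr\mc M\subset H_O$. Let $G_j\subset H$ be the reduction of $H_O\cap z^{-j}\gr\mc M$. The $G_j$ form an increasing sequence of $\theta$-invariant subsheaves, equal to $H$ for large $j$, and $[H_O:\gr\mc M]=-\sum_{j\geq0}\deg G_j$. By stability and \eqref{eq:index}, each $G_j$ is $0$ or $H$. Hence $\gr\mc M=z^mH_O$, where $m$ is the first index with $G_m=H$.
\end{proof}

\begin{prop}\label{prop:leaf}
Let $K\supset K_0$ be a field and $M$ an $H$-connection over $K$ with split residues which is not induced from $K_0$. There are an element $y\in K\setminus K_0$ and a countable subfield $K_1\subset K_0$, over which $(C,D)$ is defined, with the following property. If $V\supset K_1$ is a valuation ring of $K$ and $(M,\nabla)$ extends to a vector bundle with connection on $C_V$, then $y\in V$.
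\end{prop}

\begin{proof}
Spread $M$ out to an $H$-connection over a finitely generated $K_0$-subalgebra of $K$, and let $M_0$ be its fibre at a $K_0$-point. There is a first $j$ with $y_j(M,M_0)\ne0$. Let $y$ be a non-zero coordinate of this class in a basis of $Y_j$. It vanishes at the chosen point, so $y\notin K_0$. Let $K_1$ be a countable algebraically closed field over which $C$, $D$, $H$, $M_0$ and the basis are defined.

Given $V$, descend the extension of $(M,\nabla)$ to a finitely generated $K_1$-algebra $B\subset V$. Enlarge $B$ so that the filtration, the isomorphism with $H$ and the splittings along $D$ are defined over $\operatorname{Frac}B$. Then $y\in\operatorname{Frac}B$ by Lemma \ref{lem:coord}, and it suffices to show that $y$ is integral over $B$.

If it is not, $y$ has a pole along a prime divisor of the normalization of $B$. Lift a transcendence basis of the residue field of this divisor, and let $K_2$ be the algebraic closure of the field it generates over $K_1$. The valuation extends to a place of the function field in one variable $K_2\cdot\operatorname{Frac}B$ over $K_2$. Its ring $O$ contains $B$ and not $y$. By Lemma \ref{lem:closed} over $K_2$, the $H$-connection $M$ extends to an $H$-connection over $O$. Its classes $y_l(\,\cdot\,,M_0)$ vanish for $l<j$, since they do so generically. Thus $y_j(M,M_0)\in Y_j\otimes O$ by Lemma \ref{lem:coord}, a contradiction.
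\end{proof}

\section{Rigidity in large characteristic}

We now prove the height inequality and deduce that stable gauges do not move. From a sequence of counterexamples with $p\to\infty$ we build an $H$-connection in characteristic zero, where $H$ has small height and the connection has large height. The function $y$ of Proposition \ref{prop:leaf} must then have a pole somewhere. This is impossible because the families are complete.

\subsection{Heights}

Fix $g,n,r$. Choose an affine scheme $S$ of finite type over $\mb Z$ with a polarized family of smooth $n$-pointed curves of genus $g$, in which every such curve over an algebraically closed field occurs. Consider either connections or Higgs bundles on this family, of rank $r$ and degree zero, and let $P$ be their Hilbert polynomial.

We recall the outcome of the construction of Simpson \cite[Thm.\ 4.7]{Sim94}, extended to mixed characteristic by Langer \cite[Thm.\ 1.1]{Lan}. There is an $S$-scheme $Q$ of finite type with a family of semistable objects, from which every semistable family over a local ring is induced. It has a good quotient $\mf M$, quasi-projective over $S$, whose geometric points are the S-equivalence classes. For suitable $m'>m$, a positive power of the linearization
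\[
\lambda(\mc E)=(\det H^0(\mc E(m')))^{P(m)}\otimes(\det H^0(\mc E(m)))^{-P(m')}
\]
descends to $\mf M$ and defines a locally closed embedding in a projective space over $S$.

Let $C$ and $T$ be smooth connected projective curves over an algebraically closed field, with $C$ a fibre of our family. Let $\mc E$ be a family on $C\times T$ all of whose members are semistable, and put $h(\mc E)=-\ch_2(\mc E)$. By Grothendieck--Riemann--Roch, the determinant of $H^0(\mc E(m))$ has degree $\ch_2(\mc E)+eP(m)/r$ on $T$, where $e$ is the degree of $\mc E$ on $\{x\}\times T$. Hence
\[
\deg\lambda(\mc E)=(P(m')-P(m))\,h(\mc E).
\]
So $h(\mc E)$ is a fixed positive multiple of the projective degree of the classifying map $T\to\mf M$. In particular $h(\mc E)\ge0$, with equality if and only if this map is constant.

\subsection{The height inequality}

\begin{thm}\label{thm:height}
There is a constant $c=c(g,n,r)$ with the following property. Let $(C,D)$ and $T$ be as above, over an algebraically closed field of characteristic $p>c$. Let $\mc M$ be a family of semistable connections and $\mc N$ a family of semistable Higgs bundles on $C\times T$, of rank $r$ and degree zero. Assume that the generic member of $\mc M$ is a filtered connection with split residues, that the generic member of $\mc N$ is a filtered Higgs bundle, and that their graded objects are isomorphic and stable. Then
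\[
h(\mc M)\le c\,h(\mc N).
\]
\end{thm}

\begin{proof}
Otherwise there is, for each $i\ge1$, an example $(C_i,T_i,\mc M_i,\mc N_i)$ in characteristic $>i$ with $h(\mc M_i)>i\,h(\mc N_i)$. Let $L_i$ be an algebraic closure of the function field of $T_i$. For $a\in L_i$ let $\hgt(a)$ be the degree of its polar divisor on a finite cover of $T_i$, divided by the degree of the cover.

Fix a non-principal ultrafilter, and let $K$ be the ultraproduct of the $L_i$. It is algebraically closed of characteristic zero. Let $K_0$ be the set of $(a_i)\in K$ for which there is a constant $b$ with $\hgt(a_i)\le b\,h(\mc N_i)$ for almost all $i$. This is a subfield, and it is algebraically closed, because the height of a root of a monic polynomial is at most the sum of the heights of its coefficients. The pointed curves define a pointed curve $(C,D)$ over $K_0$.

The generic members, their filtrations, the splittings along $D$ and the isomorphisms of graded objects are points of a fixed scheme of finite type over $S$. Indeed, stable Higgs bundles form a bounded family, so the steps of the filtrations have bounded degrees. We thus obtain on $C_K$ a filtered connection $M$ with split residues and a filtered Higgs bundle $N$, with the same stable graded object $H$. By the preceding subsection, the point of $N$ in its moduli space is $K_0$-rational, and that of $M$ is not.

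We claim that $H$ is defined over $K_0$. The Higgs bundle $N$ is stable, so it is defined over $K_0$. By the Rees construction, the moduli point of $H$ is the limit of that of $(N,a\theta)$ as $a\to\infty$, so it is $K_0$-rational. As $H$ is stable, it descends to $K_0$ as a Higgs bundle. Its grading also descends: the $H^j$ are the eigenbundles of an isomorphism $(H,\theta)\cong(H,2\theta)$, and such an isomorphism is unique up to a scalar.

So $M$ is an $H$-connection with split residues which is not induced from $K_0$. Let $y=(y_i)$ and $K_1=\{a^{(1)},a^{(2)},\dots\}$ be given by Proposition \ref{prop:leaf}; we may enlarge $K_1$ to contain the coordinates of our point of $S$. Since $y\notin K_0$, for each $m$ the inequality
\[
\hgt(y_i)>m\sum_{j\le m}\hgt(a^{(j)}_i)
\]
holds for almost all $i$. Let $m_i$ be the largest $m\le i$ for which it holds. Then $m_i$ tends to infinity along the ultrafilter. Both sides are sums of pole orders, so the inequality holds at one place at least. We obtain real valuations $v_i$ of $L_i$, trivial on constants, with
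\[
v_i(y_i)=-1,\qquad v_i(a_i^{(j)})>-1/m_i\quad\text{for }j\le m_i .
\]
The set $V$ of those $(a_i)\in K$ with $\lim v_i(a_i)\ge0$ is a valuation ring. It contains $K_1$ and does not contain $y$.

Since $T_i$ is projective, $\mc M_i$ defines a point of $Q$ with values in the valuation ring of $v_i$. The ultraproduct of these rings is contained in $V$. Hence $(M,\nabla)$ extends over $V$, which contradicts Proposition \ref{prop:leaf}.
\end{proof}

\subsection{The rigidity theorem}

From now on $p_0=\max(c,r,2)$.

\begin{thm}\label{thm:rigid}
Let $p>p_0$ and let $\bM$ be a stable gauge over a field $K\supset k$. On each component of $X_k$, the moduli points of $M$ and $N$ are algebraic over $k$.
\end{thm}

\begin{proof}
We may assume that $K$ is finitely generated. Suppose that a coordinate of one of these points is transcendental. Complete it to a transcendence basis of $K$, and let $k_1$ be the algebraic closure of the field generated by the other elements of the basis. Replacing $K$ by $k_1K$, we may assume that $K$ is the function field of a smooth projective curve $T$ over $k_1$, and that one of the moduli points is non-constant on $T$.

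The Higgs field of $N$ is nilpotent, so $N$ has a $\theta$-invariant model over $T$. By Langton's theorem for Higgs bundles \cite[\S5]{Lan}, such a model can be modified along finitely many fibres into a family $\mc N$ whose members are all semistable. By Lemma \ref{lem:cartier}, $\mc M=\Car(\mc N)$ is a family of semistable connections. Its generic member is $M$, and $\ch_2(\mc M)=F^*\ch_2(\mc N)$. Sum the heights over the components of $X_k$. As $F$ has degree $p$, Theorem \ref{thm:height} gives
\[
p\sum h(\mc N)=\sum h(\mc M)\le c\sum h(\mc N).
\]
All the heights are non-negative, so they all vanish. The classifying maps are therefore constant, a contradiction.
\end{proof}

\section{Deformations and modularity}

Fix a stable gauge $\overline\bM$ over $k$. We show that the deformations of the underlying pre-gauge and those of the underlying connection form two smooth spaces of the same dimension. Gauges are the points at which two maps between these spaces agree. This gives a presentation of the deformation ring, and Theorem \ref{thm:rigid} gives its finiteness.

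\subsection{The deformation ring}

Consider two functors on artinian local $W$-algebras with residue field $k$:
\begin{itemize}
\item $\mathrm{Def}_1$ classifies deformations of the pre-gauge $\overline\bM$ with determinant $\delta$;
\item $\mathrm{Def}_0$ classifies deformations of the connection $\overline M$ with determinant $\delta$ and with residues conjugate to the $J_x$.
\end{itemize}
Here $\delta$ is regarded as a line bundle with connection. Neither functor involves $\Phi$.

Let $E$ be the sheaf of trace-free endomorphisms of $\overline H$, and let $E'\subset E\otimes\Omega$ be the subsheaf of sections whose residue at each $x$ lies in $[\Res\theta,E_x]$. Put
\[
\mc K_H=\big[E\xrightarrow{[\theta,\cdot]}E'\big]=\bigoplus_j\mc K^j_H,
\]
graded by the degree in $E$. Define $\mc K_M$ and $\mc K_N$ in the same way from $\overline M$ and $\overline N$. Define $\mc K$ from $\overline\bM$, taking the part of degree $0$ in the source and of degree $-1$ in the target.

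Since the $J_x$ are homogeneous, $\mc K_M$ and $\mc K_N$ have finite filtrations with graded complex $\mc K_H$. Writing out matrices over $\mc O[t,u]/(tu)$ shows that
\[
\mc K=\Fil^0\mc K_M\times_{\mc K_H^0}\Fil_0\mc K_N .
\]
Hence $\mc K$ and $(\mc K_M\oplus\mc K_N)/\mc K$ also have finite filtrations with graded complex $\mc K_H$.

\begin{prop}\label{prop:smooth}
The functors $\mathrm{Def}_1$ and $\mathrm{Def}_0$ are pro-represented by power series rings $R_1$ and $R_0$ over $W$ in the same number $d$ of variables. The tangent space of $\mathrm{Def}_1$ is $\HH^1(\mc K)$, and it injects into $\HH^1(\mc K_M)\oplus\HH^1(\mc K_N)$.
\end{prop}

\begin{proof}
We have $\HH^0(\mc K_H)=0$, because $\overline H$ is stable and $p\nmid r$. The Serre dual of $E'$ is the subsheaf of $E$ of sections which commute with $\Res\theta$ along $D$. So $\HH^2(\mc K_H)$ is dual to a space of trace-free endomorphisms commuting with $\theta$, and it vanishes too. Every complex with graded complex $\mc K_H$ thus has $\HH^0=\HH^2=0$, and $\HH^1$ of dimension $d=-\chi(\mc K_H)$. Applied to the quotient $(\mc K_M\oplus\mc K_N)/\mc K$, this gives the injectivity.

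It remains to check that $\mc K$ and $\mc K_M$ control the two deformation problems. Locally, objects lift along a small extension with kernel $I$: one lifts the connection matrix, keeping the residue $J_x$ and the prescribed trace. The dimension of the centralizer of $J_x$ does not depend on the characteristic, so $[J_x,\cdot]$ has torsion-free cokernel over $\mb Z$. Homogeneous matrices commuting with $J_x$ therefore lift. It follows that the residues of two local lifts differ by $[J_x,\gamma]$, where $\gamma$ is an endomorphism of the fibre with coefficients in $I$, of degree $0$ in the case of $\mathrm{Def}_1$.

The usual \v Cech argument now places infinitesimal automorphisms in $\HH^0$, differences of lifts in $\HH^1$ and obstructions in $\HH^2$. Schlessinger's criterion finishes the proof.
\end{proof}

The universal pre-gauge $\bM$ over $R_1$ gives two points of $\mathrm{Def}_0$. One is $M$. The other is $\varphi^*(\bM)$, which is defined because $R_1$ has no $p$-torsion. Its reduction is identified with $\overline M$ by $\overline\Phi$, and its determinant is $\varphi^*\delta\cong\delta$. Its residues are of the required type, since $\overline\Phi$ shows that $J_{F(x)}$ and $J_x$ have the same Jordan blocks.

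Let $\alpha,\beta:R_0=W[[Z_1,\dots,Z_d]]\to R_1$ classify these two points, and put
\[
R=R_1/\big(\alpha(Z_1)-\beta(Z_1),\dots,\alpha(Z_d)-\beta(Z_d)\big).
\]
An isomorphism between two deformations is unique when it exists. Therefore the lifts of $\overline\bM$ over $O$ correspond to the local homomorphisms $R\to O$. By Lemma \ref{lem:frob}, the ring $R/pR$ carries a gauge deforming $\overline\bM$.

\begin{prop}\label{prop:finite}
If $p>p_0$, the ring $R/pR$ is finite.
\end{prop}

\begin{proof}
Otherwise there is a non-constant local homomorphism $\rho:R/pR\to k'[[z]]$, with $k'$ finite. It defines a gauge $\bM$ over $k'[[z]]$, whose generic fibre is stable because stability is an open condition. By Theorem \ref{thm:rigid}, the classifying maps of $M$ and $N$ are constant. So the generic fibre of $M$ is isomorphic to that of the constant deformation of $\overline M$. On each component, scale such an isomorphism so that it is integral and non-zero modulo $z$. By stability it is then an isomorphism over $k'[[z]]$. Thus $M$ is a constant deformation, and so is $N$ for the same reason.

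Let $j$ be minimal such that $\rho$ is non-constant modulo $z^{j+1}$. The coefficient of $z^j$ is a non-zero vector in $\HH^1(\mc K)\otimes k'$. We have just seen that its images in $\HH^1(\mc K_M)\otimes k'$ and $\HH^1(\mc K_N)\otimes k'$ vanish. This contradicts Proposition \ref{prop:smooth}.
\end{proof}

\subsection{The modularity theorem}

We can now collect our results.

\begin{thm}\label{thm:main}
Let $p>p_0(g,n,r)$ and let $\overline\bM$ be a stable gauge of rank $r$ over $k$, for instance a stable Fontaine--Laffaille module.
\begin{enumerate}
\item The ring $R$ is a reduced complete intersection, finite and flat over $W$.
\item The gauge $\overline\bM$ has a lift, and every lift $\bM$ corresponds to a cuspidal automorphic representation $\pi(\bM)$ of $\GL(r)$ unramified outside $D$.
\item Exactly $\dim_kR/pR$ representations over $\overline{\mb Q}_p$ arise in this way.
\end{enumerate}
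\end{thm}

\begin{proof}
By Proposition \ref{prop:finite}, the $d$ relations defining $R$, together with $p$, form a system of parameters of the regular local ring $R_1$. They therefore form a regular sequence, so $R$ is a finite flat complete intersection. It is non-zero, hence has a point with values in some $O$. Proposition \ref{prop:abe} now gives (2).

To prove that $R$ is reduced, we show that $R[1/p]$ has no non-zero tangent vector. After multiplication by a power of $p$, such a vector is a homomorphism $R\to O[\varepsilon]$. It gives a gauge over $O[\varepsilon]$, hence an extension of an $F$-isocrystal $\mc E$ by itself, with $\mc E$ as in Proposition \ref{prop:abe}. The class of the extension in $H^1_{\rm rig}(U,\End\mc E)$ is fixed by Frobenius. Now $\End\mc E$ is pure of weight zero, by (A) and the Ramanujan conjecture \cite{Laf}. So this group has weights $\ge1$ \cite{Ked06}, and the class vanishes. By (K), the connection $M[1/p]$ is a constant deformation. After multiplying the vector by a further power of $p$, the lattices $M$ and $N$ are constant as well. The vector is therefore zero, which proves (1).

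There are thus $\dim_kR/pR$ homomorphisms of $W$-algebras $R\to\overline{\mb Q}_p$. Suppose that two lifts $\bM_1,\bM_2$ give the same representation. By (A) and (K), after enlarging $O$, there is an isomorphism of $F$-isocrystals $M_1[1/p]\cong M_2[1/p]$. By stability it carries $M_1$ to a scalar multiple of $M_2$ on each component. Since $\Phi(\varphi^*N_i)=M_i$, it also carries $N_1$ to a scalar multiple of $N_2$. Rescale it so that it identifies $M_1$ with $M_2$. Comparing determinants, we see that it then identifies $N_1$ with $N_2$, so it is an isomorphism of pre-gauges. Its reduction is a scalar on each component. As $p\nmid r$, we can rescale it by units to reduce to the identity and to respect the determinants. The two points of $R_1$ are then equal, which proves (3).
\end{proof}

\begin{rmk}
By \cite{LSZ19}, a periodic Higgs--de Rham flow of period $f$ on $X$ is a Fontaine--Laffaille module with coefficients in $\mb F_{p^f}$, after enlarging the field of constants. Since $p_0$ does not depend on $q$ or $k$, the theorem applies to flows of every period whose Higgs terms are stable.
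\end{rmk}

\subsection{Galois representations and Drinfeld modular forms}

\begin{cor}\label{cor:galois}
Let $p>p_0(g,0,r)$ and let $\overline\rho:\pi_1(X)\to\GL_r(k)$ be absolutely irreducible on the geometric fundamental group. Then $\overline\rho$ lifts to a representation $\pi_1(X)\to\GL_r(O)$ whose local $L$-factors are those of an everywhere unramified cuspidal automorphic representation.
\end{cor}

\begin{proof}
By \cite[4.1.1]{Katz}, $\overline\rho$ corresponds to a bundle $\overline M$ on $X_k$ with $F^*\overline M\cong\overline M$. This is a Fontaine--Laffaille module with trivial filtration and $D=\emptyset$. It becomes trivial on the Galois cover defined by $\overline\rho$. A subbundle of degree $\ge0$ pulls back to a constant subspace, invariant under the geometric monodromy group. Hence $\overline M$ is stable. A lift given by Theorem \ref{thm:main} has $N=M$, so it is a unit-root $F$-crystal. It corresponds to a representation of $\pi_1(X)$ lifting $\overline\rho$ \cite{Crew}.
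\end{proof}

Now fix a place $\infty$ of $X$, and let $A$ be the ring of functions regular away from $\infty$. Let $\mf n\subset A$ be a squarefree ideal, and take $D=\infty+\operatorname{div}\mf n$. Let $\overline\bM$ be a gauge of rank two with weights $0,1$ on each component. Its Hasse invariant is the composite
\[
F^*\overline H^0\subset\Car(\overline N)\cong\overline M\longrightarrow\overline H^0 .
\]
At a closed point $x$ of degree $m$ over $\mb F_p$, the $m$-th iterate of this map is a scalar $b_x\in k$.

\begin{cor}\label{cor:drinfeld}
Let $p>p_0(g,n,2)$. Assume that $\overline\bM$ is stable, that $\delta$ is trivial, that all the residues are non-zero, and that $b_\infty=1$. Then there is a Drinfeld cusp form $f\neq0$ of rank two, weight two and level $K_0(\mf n)$ with $T_{\mf q}f=b_{\mf q}f$ for every prime $\mf q\nmid\mf n$ of $A$.
\end{cor}

\begin{proof}
Take a lift $\bM$, and twist $\pi(\bM)$ by half a Tate twist to get a representation $\pi$ with trivial central character. Modulo the maximal ideal of $O$, the Frobenius $\varphi^*M\to M$ factors as $F^*\overline M\to F^*\overline H^0\subset\overline M$. So its trace at a closed point $x$ reduces to $b_x$.

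At a point $x$ of $D$ the monodromy operator is non-zero and nilpotent. By (A), $L(\pi_x)$ and $L(\pi_x\times\pi_x^\vee)$ are the factors of an unramified twist of the Steinberg representation, which forces $\pi_x$ to be such a twist. The twist is by a sign, which is the unit eigenvalue of Frobenius and so reduces to $b_x$. Thus $\pi_\infty$ is the Steinberg representation, and $\pi$ has conductor $\mf n$ away from $\infty$.

Its new vector is a cuspidal harmonic cochain of level $K_0(\mf n)$ \cite[\S4]{GR}. Scale it to be integral with non-zero reduction. The reduction is an eigenvector with eigenvalues $b_{\mf q}$. The residue isomorphism \cite[\S6.5]{GR} identifies it with a Drinfeld cusp form of weight two.
\end{proof}

\section*{Summary of notation}

\noindent{\bf Curves and coefficients:}
\begin{itemize}
\item $(X,D)$ is a pointed curve of type $(g,n)$ over $\mb F_q$, $(\mc X,\mc D)$ its lift, and $U=X\setminus D$;
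\item $k$ is a finite field of characteristic $p$, $W=W(k)$, and $F=\mathrm{Frob}_X\times\mathrm{id}$;
\item $\Omega$ is the sheaf of logarithmic differentials and $\Car$ the inverse Cartier transform.
\end{itemize}

\noindent{\bf Gauges and their deformations:}
\begin{itemize}
\item $\bM$ is a gauge, $M$ and $N$ its specializations at $t=1$ and $u=1$, and $H$ their common graded object modulo $p$;
\item $J_x$ are the residue matrices and $\delta$ is the fixed determinant;
\item $h=-\ch_2$ is the height of a family;
\item $R_1$, $R_0$ and $R$ are the deformation rings of the pre-gauge, the connection and the gauge.
\end{itemize}

\end{document}
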